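\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise]{cleveref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\Crefname{thm}{Theorem}{Theorems}
\Crefname{lem}{Lemma}{Lemmata}
\Crefname{prop}{Proposition}{Propositions}
\Crefname{cor}{Corollary}{Corollaries}
\Crefname{q}{Question}{Questions}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\FP}{\mathtt{FP}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Hom}{Hom}
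\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\wt}{wt}

\title[Division rings and deep kernels]{Hughes-free division rings and the cohomological dimension of deep kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a locally indicable group of type $\FP(\Q)$ and of rational cohomological dimension $n$, with $b_n^{(2)}(G)=0$. We find a finite set $F$ of non-trivial elements of $G$ such that $\cd_\Q(N)<n$ for every normal subgroup $N$ that misses $F$ and has locally indicable quotient. The same holds over any field $k$ for which $kG$ has a Hughes-free division ring. Earlier theorems of this kind required the quotient to be polycyclic or $G$ to lie in a special family. In dimension two the kernels are free, which answers a question of Fisher and S\'anchez-Peralta.

The source of these results is a splitting theorem: a matrix over $kG$ that is injective over the division ring is split injective over every sufficiently deep convex subgroup of a Conradian order.
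\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and let $G$ be a locally indicable group. Among the division rings that might contain $kG$ there is a preferred one, the \emph{Hughes-free} division ring $\D_{kG}$, which is unique when it exists \cite{Hughes70}. It is known to exist in the following cases:
\begin{enumerate}
\item $k$ has characteristic zero, by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL};
\item $G$ is residually (locally indicable and amenable), by Jaikin-Zapirain \cite{Jaikin};
\item $G$ is virtually compact special or a $3$-manifold group, by Fisher and S\'anchez-Peralta \cite{FSP}.
\end{enumerate}
See \cite{FGS} for recent combination theorems. Torsion-freeness alone does not guarantee an embedding into a division ring, since the Zero Divisor Conjecture has been disproved in characteristic two \cite{OpenAI}.

The division ring gives Betti numbers $b_n^{\D_{kG}}(G)$, which for $k=\Q$ are the $L^2$-Betti numbers $b_n^{(2)}(G)$. One of the main reasons for constructing it is that the vanishing of these numbers can be turned into group theory. Kielak and Linton \cite{KL} proved that a hyperbolic virtually compact special group of rational cohomological dimension two is virtually free-by-cyclic if $b_2^{(2)}=0$, and the division rings of \cite{FSP} carried their method to arbitrary fields. The principle that a vanishing top Betti number produces a kernel of smaller dimension was then established for RFRS groups \cite{Fisher}, for residually (poly-$\Z$ virtually nilpotent) groups \cite{FK}, and for residually poly-$\Z$ groups \cite{FSP26}. In the last of these articles, Fisher and S\'anchez-Peralta ask whether polycyclicity plays any role.

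\begin{q}[\cite{FSP26}]\label{q:FSP}
Suppose that $\mathcal C$ is a class of locally indicable groups closed under products, and that $G$ is finitely generated and residually $\mathcal C$, with $\cd_\Q(G)\leqslant 2$ and $b_2^{(2)}(G)=0$. Must $G$ be free-by-$\mathcal C$?
\end{q}

They record positive answers for one-relator groups, due to Linton \cite{Linton}, and for limit groups, due to Kochloukova \cite{Koch}. We answer the question in general, and prove the corresponding statement in every dimension.

\begin{thm}[\cref{thm:drop}]\label{thm:main}
Let $G$ be a countable locally indicable group and let $k$ be a field such that $\D_{kG}$ exists. Let $n\geqslant 1$, and suppose that $G$ is of type $\FP_{n-1}(k)$, that $\cd_k(G)\leqslant n$, and that $b_n^{\D_{kG}}(G)=0$. Then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that
\[
\cd_k(N)<n
\]
for every $N\trianglelefteqslant G$ with $N\cap F=\varnothing$ and $G/N$ locally indicable.
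\end{thm}

The quotient need not be amenable or finitely presented, and one set $F$ serves for all quotients. The theorem is a consequence of the following statement about matrices. We call a subgroup $C\leqslant G$ \emph{Conrad convex} if it is convex for some Conradian order on $G$; normal subgroups with locally indicable quotient are examples. We say that $C$ \emph{avoids} a set $F$ if it contains no conjugate of an element of $F$.

\begin{thm}[\cref{thm:split}]\label{thm:introsplit}
Let $G$ be a countable locally indicable group such that $\D_{kG}$ exists. Let $\mu\colon kG^a\to kG^b$ be a map of finitely generated free right $kG$-modules that becomes injective over $\D_{kG}$. Then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $\mu$ has a $kC$-linear left inverse for every Conrad convex subgroup $C$ that avoids $F$.
\end{thm}

We should be clear about what is not proved. The central open problem in this area is whether $\D_{kG}$ exists for every locally indicable group in positive characteristic, and we do not settle it. Our results are unconditional in characteristic zero; in characteristic $p$ they take the division ring as given.

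\subsection*{Consequences in dimension two}

Here the finiteness hypothesis is just finite generation, and the kernels are free.

\begin{cor}[\cref{cor:free}]\label{cor:introfree}
Let $G$ be a finitely generated locally indicable group with $\cd_\Q(G)\leqslant2$ and $b_2^{(2)}(G)=0$. Then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that every Conrad convex subgroup avoiding $F$ is free. In particular, \cref{q:FSP} has a positive answer.
\end{cor}

When the quotients are amenable, the vanishing of $b_2^{(2)}$ is also necessary.

\begin{cor}[\cref{cor:amenable}]
Let $G$ be finitely generated with $\cd_\Q(G)\leqslant 2$, and let $N_1\geqslant N_2\geqslant\cdots$ be normal subgroups with trivial intersection and with locally indicable amenable quotients. Then $b_2^{(2)}(G)=0$ if and only if $N_i$ is free for all large $i$. In that case $b_2^{\D_{kG}}(G)=0$ for every field $k$, and $G$ has the Haagerup property.
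\end{cor}

This applies, for example, to the rational derived series of any residually rationally solvable group. Such groups may contain $\mathrm{BS}(1,2)$, and are then not residually poly-$\Z$.

\subsection*{Comparison with earlier arguments}

The proof in \cite{FSP26} writes a coinduced module as a sum of finitely many modules of well-ordered series, one for each orthant of a polycyclic coordinate system. No such coordinates are available for a general quotient. We use only one order and its reverse, as Fisher does for maps to $\Z$ \cite{Fisher}. A left inverse of $\mu$ over $\D_{kG}$ can be expanded upwards or downwards, and the supports of the two kinds of expansion have finite intersections. The classical fact that two countable families of sets with this property can be separated lets us glue the expansions into a finitely supported left inverse.

For this to work, the coefficients of the expansions must lie in $kC$. We show that the leading term of an element of $\D_{kG}$ is a locally constant function on the compact space of Conradian orders, and read off $F$ from its finitely many values. This step is modelled on the work of Kielak \cite{Kielak} and Okun--Schreve \cite{OS} on approximating the division ring by Novikov rings. It uses Gr\"ater's series model of $\D_{kG}$ \cite{Grater}, and an induction on complexity due to Hughes \cite{Hughes70}, in the form given to it by Dicks, Herbera, and S\'anchez \cite{DHS}.

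\subsection*{Organisation of the paper}

\cref{sec:prelims} collects what we need about Conradian orders and Hughes-free division rings. In \cref{sec:cx} we set up the complexity of a rational expression. Leading terms are studied in \cref{sec:lt}, and the splitting theorem is proved in \cref{sec:split}. In \cref{sec:drop} we deduce \cref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:prelims}

Throughout, $k$ is a field and $G$ is a countable locally indicable group.

\subsection{Conradian orders}

An \emph{order} on $G$ means a left-invariant total order. If $C$ is a convex subgroup, then the cosets $gC$ are intervals, so $G/C$ is totally ordered. A homomorphism $\varphi$ from a subgroup of $G$ to $\R$ is \emph{order-preserving} if $h\geqslant 1$ implies $\varphi(h)\geqslant 0$. In that case $\varphi(g)<\varphi(h)$ implies $g<h$.

An order is \emph{Conradian} if $h\inv gh^2>1$ for all $g,h>1$. This is a closed condition on the sign function of the order, so the Conradian orders form a compact subspace $\CO(G)$ of $\{\pm1\}^{G\smallsetminus\{1\}}$. The following facts are due to Brodski\u{\i} and Conrad.

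\begin{thm}[{see \cite[Section 3.2]{DNR}}]\label{thm:conrad}
A group has a Conradian order if and only if it is locally indicable. If $H$ is a non-trivial finitely generated subgroup of a group with a Conradian order, then there are a convex subgroup $B\geqslant H$ and an order-preserving homomorphism $\theta\colon B\to\R$ with $\theta(H)\neq0$.
\end{thm}

Conversely, an order is Conradian if every non-trivial finitely generated subgroup has a non-zero order-preserving homomorphism to $\R$: apply such a homomorphism on $\langle g,h\rangle$ to $h\inv gh^2$. This criterion shows that the following orders are Conradian:
\begin{enumerate}
\item the reverse $\overline\sigma$ of a Conradian order $\sigma$;
\item for $\sigma\in\CO(G)$ and $g\in G$, the order $\sigma^g$ in which $a<b$ if and only if $ag<_\sigma bg$;
\item the lexicographic order built from Conradian orders on $G/N$ and $N$, where $N\trianglelefteqslant G$.
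\end{enumerate}
By the last item, $N$ is Conrad convex whenever $G/N$ is locally indicable.

\subsection{Hughes-free division rings}

Let $\D\supseteq kG$ be a division ring generated by $kG$. For $K\leqslant G$, write $\D_K$ for the division subring generated by $kK$. The ring $\D$ is \emph{Hughes-free} if, whenever $H\leqslant G$ is finitely generated and $H/K=\langle tK\rangle\cong\Z$, the powers of $t$ are left-linearly independent over $\D_K$. \emph{From now on we assume that the Hughes-free division ring $\D=\D_{kG}$ exists.}

For $\sigma\in\CO(G)$, let $V_\sigma$ be the space of formal sums $\sum_{g\in G}c_gg$, with $c_g\in k$, whose support is well-ordered by $\sigma$. It is a left $kG$-module.

\begin{thm}[{Gr\"ater \cite[Theorem 8.1 and Corollary 8.3]{Grater}}]\label{thm:grater}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item For every $K\leqslant G$, representatives of distinct cosets $Kg$ are left-linearly independent over $\D_K$.
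\item For every $\sigma\in\CO(G)$, the $kG$-module structure of $V_\sigma$ extends to a $\D$-module structure.
\end{enumerate}
\end{thm}

For $S\subseteq G$, let $V_\sigma(S)$ consist of the series supported in $S$. We abbreviate $V_\sigma(\{h:h\geqslant g\})$ to $V_{\geqslant g}$, define $V_{>g}$ similarly, and drop $\sigma$ when it is clear.

\begin{lem}\label{lem:basic}
Let $\sigma\in\CO(G)$.
\begin{enumerate}[label=(\arabic*)]
\item If $K\leqslant G$ and $KS=S$, then $\D_K$ preserves $V_\sigma(S)$.
\item For $g\in G$, the map $u\mapsto ug$ is an isomorphism of $\D$-modules $V_{\sigma^g}\to V_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements of $\D$ that commute with a given $k$-linear map between two $\D$-modules form a division subring. For (1), apply this to the map that restricts a series to $S$, which commutes with $kK$. For (2), apply it to the bijection $u\mapsto ug$, which commutes with $kG$.
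\end{proof}

\subsection{Expansion along a character}\label{subsec:nov}

Let $H\leqslant G$ be finitely generated, let $\varphi\colon H\to\R$ be a non-zero homomorphism, and put $K=\ker\varphi$. For $\lambda=\varphi(h)$, put $\Gamma_\lambda=\D_Kh$. By \cref{thm:grater}(1), the sum $\Gamma=\bigoplus_\lambda\Gamma_\lambda$ is direct, and it is a crossed product of $\D_K$ with the finitely generated free abelian group $\varphi(H)$. Hence $\Gamma$ is a Noetherian domain, and
\[
\D_H=\{p\inv q: p,q\in\Gamma,\ p\neq 0\}.
\]

The series $\sum_\lambda x_\lambda$ with $x_\lambda\in\Gamma_\lambda$, having finitely many non-zero terms below each real number, form a division ring, in which inverses are computed by geometric series. It contains $\Gamma$, and therefore contains $\D_H$. Thus each $x\in\D_H$ has \emph{components} $x_\lambda\in\Gamma_\lambda\subseteq\D$. If $x\ne0$, we write $\ini_\varphi(x)$ for its lowest non-zero component and $\deg(x)$ for the degree of that component. The map $\ini_\varphi$ is multiplicative, and is unchanged if $\varphi$ is multiplied by a positive number.

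\begin{lem}\label{lem:perturb}
Let $0\neq x\in\D_H$. Then $\ini_\psi(x)=\ini_\psi(\ini_\varphi(x))$ for all $\psi\in\Hom(H,\R)$ close enough to $\varphi$.
\end{lem}

\begin{proof}
Let $K_0$ be the kernel of $H\to H_1(H;\Q)$. As above, $x=p\inv q$ with $p$ and $q$ in the crossed product of $\D_{K_0}$ with $H/K_0$. By multiplicativity it suffices to treat $p$ and $q$.

Write $p=\sum_{h\in S}d_hh$, where $0\neq d_h\in\D_{K_0}$ and $S$ is a finite set of elements in distinct cosets of $K_0$. No non-empty subsum vanishes, so $\ini_\psi(p)$ is the subsum over those $h\in S$ that minimise $\psi$. If $\psi$ is close to $\varphi$, then all of these also minimise $\varphi$. The same applies to $q$.
\end{proof}

\subsection{Agrarian homology}

Let $P_\bullet$ be a projective resolution of the trivial right $kG$-module $k$. We set
\[
b_n^{\D}(G)=\dim_\D H_n(P_\bullet\otimes_{kG}\D).
\]
For $k=\Q$, the ring $\D$ exists and is the division closure of $\Q G$ in the algebra of affiliated operators, so $b_n^{\D}(G)=b_n^{(2)}(G)$ \cite{JL}.

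\section{The complexity of a rational expression}\label{sec:cx}

The material of this section is a version of \cite{DHS}. We include the proofs because we need them for real characters. Write $\oplus$ and $\otimes$ for the natural sum and product of ordinals. These are commutative and associative, $\otimes$ distributes over $\oplus$, and $\omega^\alpha\otimes\omega^\beta=\omega^{\alpha\oplus\beta}$. The sum is strictly increasing in each variable, and so is the product of non-zero ordinals. The ordinals below $\omega^\alpha$ are closed under $\oplus$, and those below $\omega^{\omega^\alpha}$ are closed under both operations.

\begin{defn}
We define terms and expressions recursively, together with their values in $\D$ and their weights. A \emph{term} is a formal product
\[
t=c\,e_1\inv\cdots e_r\inv\,g\qquad(r\geqslant0),
\]
where $c\in k^\times$, $g\in G$, and the $e_i$ are expressions with non-zero value. An \emph{expression} is a finite formal sum $e=t_1+\dots+t_s$ of terms. Their weights are
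\[
\wt(t)=\bigotimes_{i=1}^r\omega^{\omega^{\wt(e_i)}},\qquad \wt(e)=\bigoplus_{j=1}^s\wt(t_j).
\]
The \emph{complexity} $\cx(x)$ of $x\in\D$ is the least weight of an expression with value $x$.
\end{defn}

Conjugating all group elements in an expression by $g$ conjugates its value and preserves its weight. Using $ge\inv=(geg\inv)\inv g$, we can therefore rewrite a product of terms as a term, whose weight is the product of the weights. It follows that every element of $\D$ is the value of an expression, and that
\begin{gather*}
\cx(x+y)\leqslant\cx(x)\oplus\cx(y),\qquad \cx(xy)\leqslant\cx(x)\otimes\cx(y),\\
\cx(x\inv)\leqslant\omega^{\omega^{\cx(x)}}\quad(x\neq0).
\end{gather*}
Multiplication by a \emph{monomial} $cg$, with $c\in k^\times$ and $g\in G$, does not change complexity.

Call a non-empty expression \emph{based} if the group element at the end of its first term is $1$, and all the expressions $e_i$ in all of its terms are based. Conjugates of based expressions are based. Let $H(e)$ be the subgroup generated by the finitely many group elements that occur in $e$, at any depth.

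\begin{lem}\label{lem:based}
Every non-zero $x\in\D$ can be written as $x=gy$, where $g\in G$ and $y$ is the value of a based expression of weight $\cx(x)$.
\end{lem}

\begin{proof}
We show by induction on depth that a non-empty expression $e$ has the same value as $e'g$, for some $g\in G$ and some based $e'$ of the same weight. In each term of $e$, replace each $e_i$ by $e_i'g_i$, and move the elements $g_i\inv$ to the right end of the term by conjugation. Then factor out, on the right, the group element at the end of the first term. Finally, $e'g=g(g\inv e'g)$.
\end{proof}

\begin{prop}\label{prop:cx}
Let $H\leqslant G$ be finitely generated, let $\varphi\colon H\to\R$ be a homomorphism, and let $e$ be a based expression with $H(e)\leqslant H$ and $\varphi(H(e))\neq0$. Then every component of the value of $e$ has complexity less than $\wt(e)$.
\end{prop}

\begin{proof}
We induct on the depth of $e$. Let $t=c\,e_1\inv\cdots e_r\inv g$ be a term of $e$, and put $\nu_i=\omega^{\omega^{\wt(e_i)}}$. Say that $e_i$ is \emph{active} if $\varphi(H(e_i))\neq0$.

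If $e_i$ is not active, then the value of $e_i\inv$ lies in $\Gamma_0$ and has complexity at most $\nu_i$. If $e_i$ is active, then by induction all components of its value $a$ have complexity less than $\wt(e_i)$. By the geometric series, each component of $a\inv$ is a finite sum of signed products of $\ini_\varphi(a)\inv$ and components of $a$. All these factors have complexity less than $\nu_i$, and hence so does each component of $a\inv$.

Suppose that some $e_i$ is active. Each component of $t$ is a finite sum of products $c\,z_1\cdots z_r\,g$, where $z_i$ is a component of $e_i\inv$. Each product has complexity less than $\nu_1\otimes\dots\otimes\nu_r=\wt(t)$. Since $\wt(t)$ is a power of $\omega$, every component of $t$ has complexity less than $\wt(t)$. If no $e_i$ is active, then the value of $t$ lies in $\Gamma_{\varphi(g)}$ and has complexity at most $\wt(t)$.

Now write $e=t_1+\dots+t_s$. If some term contains an active expression, the claim follows by adding up these bounds. Otherwise $t_j$ is homogeneous of degree $\varphi(g_j)$, where $g_j$ is its last letter. We have $\varphi(g_1)=0$ because $e$ is based, and $\varphi(g_j)\neq0$ for some $j$ because $\varphi(H(e))\ne0$. Each component of $e$ is then the sum of a proper subset of the terms, and the claim follows again.
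\end{proof}

\section{Leading terms}\label{sec:lt}

Let $\sigma\in\CO(G)$ and $0\neq x\in\D$. Since $x$ is invertible, the series $x\cdot1\in V_\sigma$ is non-zero. Its lowest term is a monomial, which we call the \emph{leading term} of $x$ and denote by $\lt_\sigma(x)$. Note that $\lt_\sigma(gx)=g\lt_\sigma(x)$ for $g\in G$.

\begin{lem}\label{lem:level}
Let $\sigma\in\CO(G)$, let $H$, $B$, and $\theta$ be as in \cref{thm:conrad}, and put $\varphi=\theta|_H$. Let $0\neq y\in\D_H$, and put $y_0=\ini_\varphi(y)$ and $\lambda=\deg(y)$. Then $y_0\cdot 1$ is supported in $\theta\inv(\lambda)$, and every series in $(y-y_0)V_{\geqslant1}$ is supported strictly above $\theta\inv(\lambda)$. In particular, $\lt_\sigma(y)=\lt_\sigma(y_0)$.
\end{lem}

\begin{proof}
Let $B^+$ be the set of elements of $G$ lying above $B$. Both $B$ and $B^+$ are invariant under left multiplication by $H$, so $\D_H$ preserves $V(B)$ and $V(B^+)$ by \cref{lem:basic}. For $0\neq u\in V(B)$, let $\deg(u)$ be the least value of $\theta$ on the support of $u$.

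The sets $\theta\inv(\rho)$ and $\theta\inv(\rho,\infty)$ are invariant under $\ker\varphi$. So a non-zero element of $\Gamma_\kappa$ maps $V(\theta\inv(\rho))$ injectively into $V(\theta\inv(\kappa+\rho))$, and maps $V(\theta\inv(\rho,\infty))$ into $V(\theta\inv(\kappa+\rho,\infty))$. This proves the first claim, and shows that $\deg(pu)=\deg(p)+\deg(u)$ for $0\neq p\in\Gamma$. If $z=p\inv q\in\D_H$ is non-zero, then applying this to $p(zu)=qu$ gives
\[
\deg(zu)=\deg(z)+\deg(u).
\]

An element of $V_{\geqslant1}$ is the sum of a series in $V(\theta\inv[0,\infty))$ and a series in $V(B^+)$. Since $y-y_0$ is zero or has degree greater than $\lambda$, it maps $V_{\geqslant 1}$ into $V(\theta\inv(\lambda,\infty)\cup B^+)$.
\end{proof}

\begin{thm}\label{thm:lt}
Let $0\neq x\in\D$.
\begin{enumerate}[label=(\arabic*)]
\item If $\sigma\in\CO(G)$ and $\lt_\sigma(x)=c\gamma$, then $(x-c\gamma)V_{\geqslant1}\subseteq V_{>\gamma}$.
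\item The function $\sigma\mapsto\lt_\sigma(x)$ is locally constant on $\CO(G)$. In particular, it takes finitely many values.
\end{enumerate}
\end{thm}

\begin{proof}
We induct on $\cx(x)$. Both statements are unaffected by multiplying $x$ on the left by an element of $G$. By \cref{lem:based}, we may therefore assume that $x$ is the value of a based expression $e$ of weight $\cx(x)$. Put $H=H(e)$. If $H$ is trivial, then $x\in k$ and there is nothing to prove.

Otherwise, for each $\tau\in\CO(G)$, \cref{thm:conrad} provides a non-zero $\tau$-order-preserving homomorphism $\varphi_\tau\colon H\to\R$. We scale it to have length one for a fixed norm on $\Hom(H,\R)$. Fix $\sigma$, and put $x_0=\ini_{\varphi_\sigma}(x)$. By \cref{prop:cx} we have $\cx(x_0)<\cx(x)$, so the theorem holds for $x_0$.

(1) By \cref{lem:level}, $\lt_\sigma(x_0)=c\gamma$ and $(x-x_0)V_{\geqslant 1}\subseteq V_{>\gamma}$. By induction, $(x_0-c\gamma)V_{\geqslant1}\subseteq V_{>\gamma}$. Add the two inclusions.

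(2) We first check that $\varphi_\tau\to\varphi_\sigma$ as $\tau\to\sigma$. Suppose that $\tau_i\to\sigma$ and $\varphi_{\tau_i}\to\psi$. If $\varphi_\sigma(h)>0$, then $h>1$ for $\sigma$, and hence for $\tau_i$ when $i$ is large. Thus $\psi(h)\geqslant0$. It follows that $\psi$ is non-negative on the half-space of $H_1(H;\R)$ on which $\varphi_\sigma$ is non-negative. Both have length one, so $\psi=\varphi_\sigma$. The claim follows by compactness of the unit sphere.

By \cref{lem:perturb}, we now have $\ini_{\varphi_\tau}(x)=\ini_{\varphi_\tau}(x_0)$ for $\tau$ near $\sigma$. Applying \cref{lem:level} to $x$ and to $x_0$, for the order $\tau$, gives $\lt_\tau(x)=\lt_\tau(x_0)$. By induction, the right-hand side is constant near $\sigma$.
\end{proof}

By \cref{lem:basic}(2), these results can be moved from $1$ to any $g\in G$.

\begin{cor}\label{cor:mono}
Let $\sigma\in\CO(G)$, $g\in G$, and $0\neq x\in\D$. If $\lt_{\sigma^g}(x)=c\gamma$, then $c\gamma g$ is the lowest term of $x\cdot g\in V_\sigma$, and $xV_{\geqslant g}\subseteq V_{\geqslant\gamma g}$.
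\end{cor}

\section{Splitting over convex subgroups}\label{sec:split}

Let $\sigma\in\CO(G)$ and let $C$ be a convex subgroup. Let $V_\sigma^C\subseteq V_\sigma$ consist of the series whose support meets every coset $gC$ in a finite set. Equivalently, these are the sums, over a well-ordered set of cosets, of one finitely supported element on each coset. From this description, $V_\sigma^C$ is a $(kG,kC)$-bimodule containing $kG$. Define
\[
\Lambda(\sigma,C)=\{x\in\D: x \text{ preserves } V_\sigma^C \text{ and acts on it right } kC\text{-linearly}\}.
\]
This is a subring of $\D$ containing $kG$.

For $0\neq x\in\D$, let $F(x)$ be the set of all $\gamma\inv\gamma'$ such that, for some $\tau\in\CO(G)$ and $c,c'\in k^\times$,
\[
\lt_\tau(x)=c\gamma,\qquad x\neq c\gamma,\qquad \lt_\tau(x-c\gamma)=c'\gamma'.
\]
Here $\gamma'>_\tau\gamma$, so $1\notin F(x)$. Applying \cref{thm:lt}(2) to $x$, and then to the finitely many elements $x-c\gamma$, shows that $F(x)$ is finite.

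\begin{lem}\label{lem:inverse}
If $0\neq x\in\Lambda(\sigma,C)$ and $C$ avoids $F(x)$, then $x\inv\in\Lambda(\sigma,C)$.
\end{lem}

\begin{proof}
Let $g\in G$. Put $c\gamma=\lt_{\sigma^g}(x)$ and $y=x-c\gamma\in\Lambda(\sigma,C)$. We claim:
\begin{itemize}
\item[$(*)$] if $u\in V_\sigma$ is supported in cosets $\geqslant gC$, then $yu$ is supported in cosets $>\gamma gC$.
\end{itemize}
We may assume $y\neq0$. Let $\lt_{\sigma^g}(y)=c'\gamma'$. By \cref{cor:mono}, the support of $y\cdot g$ starts at $\gamma'g$, and $\gamma'g>\gamma g$. Since $\gamma\inv\gamma'\in F(x)$, we have $g\inv\gamma\inv\gamma'g\notin C$, and so $\gamma'gC>\gamma gC$. Thus $y\cdot g$ is supported in cosets above $\gamma gC$. By right $kC$-linearity, the same is true of $y\cdot g'$ for every $g'\in gC$. A series $u$ as in $(*)$ lies in $V_{\geqslant g'}$ for some $g'\in gC$, so $(*)$ follows from \cref{cor:mono} applied to $y$ and $g'$.

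Now let $m\in V^C_\sigma$, and suppose that $u=x\inv m$ is not in $V_\sigma^C$. Let $gC$ be the least coset that meets the support of $u$ in an infinite set. Write $u=u'+u''$, where $u'$ is the part of $u$ below $gC$. Then $u'\in V^C_\sigma$, so
\[
xu''=m-xu'\in V_\sigma^C.
\]
On the other hand, $(*)$ shows that $xu''$ agrees with $c\gamma u''$ on the coset $\gamma gC$, where it therefore has infinite support. This is a contradiction. Hence $x$ restricts to a right $kC$-linear bijection of $V_\sigma^C$, and $x\inv\in\Lambda(\sigma,C)$.
\end{proof}

\begin{prop}\label{prop:deep}
For every $x\in\D$ there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $x\in\Lambda(\sigma,C)$ for all $\sigma\in\CO(G)$ and all $\sigma$-convex subgroups $C$ that avoid $F$.
\end{prop}

\begin{proof}
The elements with this property form a subring containing $kG$. If $F$ works for $x\neq0$, then $F\cup F(x)$ works for $x\inv$, by \cref{lem:inverse}. So this subring is all of $\D$.
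\end{proof}

\begin{thm}\label{thm:split}
Let $\mu\colon kG^a\to kG^b$ be a map of finitely generated free right $kG$-modules such that $\mu\otimes_{kG}\D$ is injective. Then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $\mu$ has a $kC$-linear left inverse for every Conrad convex subgroup $C$ that avoids $F$.
\end{thm}

\begin{proof}
The map $\mu$ is left multiplication on columns by a matrix $M$, and there is a matrix $W$ over $\D$ with $WM=I$. Let $F$ be the union of the sets given by \cref{prop:deep} for the entries of $W$.

Let $C$ be convex for $\sigma\in\CO(G)$, and suppose that $C$ avoids $F$. Then $C$ is also convex for $\overline\sigma$. Letting $W$ act on $V_\sigma^b$ and on $V_{\overline\sigma}^b$ gives right $kC$-linear maps
\[
W^+\colon kG^b\to(V_\sigma^C)^a,\qquad W^-\colon kG^b\to(V_{\overline\sigma}^C)^a,
\]
and $W^\pm\mu(w)=w$ for all $w\in kG^a$.

Choose a countable basis $y_1,y_2,\dots$ of $kG^b$ as a right $kC$-module. Let $A_j\subseteq G/C$ be the set of cosets that meet the support of some entry of $W^+y_j$, and define $B_j$ in the same way using $W^-y_j$. Each $A_i$ is well-ordered by $\sigma$ and each $B_j$ is well-ordered by $\overline\sigma$. Hence $A_i\cap B_j$ is finite for all $i$ and $j$. Put
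\[
Z=\bigcup_j\Big(A_j\smallsetminus\bigcup_{i\leqslant j}B_i\Big).
\]
Then
\[
A_j\smallsetminus Z\subseteq\bigcup_{i\leqslant j}(A_j\cap B_i)\qquad\text{and}\qquad B_j\cap Z\subseteq\bigcup_{i<j}(A_i\cap B_j),
\]
so both sets are finite.

For $y\in kG^b$, let $r(y)$ be the column of formal sums that agrees with $W^-y$ on the cosets in $Z$, and with $W^+y$ on all other cosets. The map $r$ is right $kC$-linear, since restriction to a union of cosets is. Each $r(y_j)$ is supported on finitely many cosets and has finite support in each of them. Thus $r$ takes values in $kG^a$. Finally, $r\mu(w)=w$, because $W^+\mu(w)$ and $W^-\mu(w)$ are both equal to $w$.
\end{proof}

\section{The dimension of deep kernels}\label{sec:drop}

The following theorem contains \cref{thm:main}, since a normal subgroup avoids $F$ as soon as it is disjoint from $F$.

\begin{thm}\label{thm:drop}
Let $n\geqslant1$. Suppose that $G$ is of type $\FP_{n-1}(k)$, that $\cd_k(G)\leqslant n$, and that $b_n^\D(G)=0$. Then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $\cd_k(C)<n$ for every Conrad convex subgroup $C$ that avoids $F$.
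\end{thm}

\begin{proof}
Take a projective resolution
\[
0\longrightarrow P_n\xrightarrow{\ \partial\ }P_{n-1}\longrightarrow\cdots\longrightarrow P_0\longrightarrow k\longrightarrow 0
\]
in which $P_0,\dots,P_{n-1}$ are finitely generated and free. By hypothesis $\partial\otimes\D$ is injective, so $P_n\otimes\D$ is finite-dimensional.

It follows, as in \cite{JLin}, that $P_n$ is finitely generated. Indeed, write $P_n$ as a summand of a free module $kG^{(I)}$. The subspace $P_n\otimes\D\subseteq\D^{(I)}$ is spanned by finitely many vectors, so it is supported on a finite set $J\subseteq I$. Hence $P_n\subseteq kG^J$, and $P_n$ is the image of $kG^J$ under the projection onto $P_n$.

Choose $P'$ with $P_n\oplus P'\cong kG^a$, and consider
\[
\mu\colon P_n\oplus P'\longrightarrow P_{n-1}\oplus P_n\oplus P',\qquad (u,v)\longmapsto(\partial u,0,v).
\]
This is a map of finitely generated free modules, and it is injective over $\D$. Let $F$ be the set given by \cref{thm:split}. If $C$ is Conrad convex and avoids $F$, then $\mu$, and therefore $\partial$, is split injective over $kC$. So $P_{n-1}/\partial P_n$ is projective over $kC$, and $k$ has a projective $kC$-resolution of length $n-1$.
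\end{proof}

\begin{cor}\label{cor:free}
Let $G$ be a finitely generated locally indicable group with $\cd_\Q(G)\leqslant 2$ and $b_2^{(2)}(G)=0$. Then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that every Conrad convex subgroup avoiding $F$ is free. In particular, the kernel of a homomorphism from $G$ to a locally indicable group is free as soon as no element of $F$ is mapped to the identity.
\end{cor}

\begin{proof}
Apply \cref{thm:drop} with $k=\Q$ and $n=2$. A torsion-free group of rational cohomological dimension at most one is free, by Dunwoody's theorem \cite{Dunwoody}.
\end{proof}

To answer \cref{q:FSP}, note that a residually $\mathcal C$ group is locally indicable. If $(N_i)$ is a residual chain with $G/N_i\in\mathcal C$, which is the convention of \cite{FSP26}, then $N_i$ misses $F$ for large $i$ and is therefore free. If we know only that each non-trivial element survives in a member of $\mathcal C$, then the product of finitely many such maps is a homomorphism to a member of $\mathcal C$ with free kernel.

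For amenable quotients there is a converse, which is well known; in characteristic zero it is a case of a theorem of Gaboriau.

\begin{prop}\label{prop:converse}
Let $N\trianglelefteqslant G$, with $G/N$ amenable and $\cd_k(N)<n$. Then $b_n^\D(G)=0$.
\end{prop}

\begin{proof}
By \cref{thm:grater}(1), the subring $R\subseteq\D$ generated by $\D_N$ and $G$ is a crossed product of $\D_N$ with $G/N$, and $R\cong kG\otimes_{kN}\D_N$. It is a domain, so it is an Ore domain by Tamari's argument (see \cite[Section 2]{KielakBNS}). Thus $\D$ is its ring of fractions, and is flat over it. Hence
\[
H_n(P_\bullet\otimes_{kG}\D)\cong H_n(P_\bullet\otimes_{kG}R)\otimes_R\D.
\]
Finally, $H_n(P_\bullet\otimes_{kG}R)\cong H_n(N;\D_N)=0$.
\end{proof}

\begin{cor}\label{cor:amenable}
Let $G$ be finitely generated with $\cd_\Q(G)\leqslant 2$, and let $N_1\geqslant N_2\geqslant\cdots$ be normal subgroups with trivial intersection and with locally indicable amenable quotients. The following are equivalent:
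\begin{enumerate}[label=(\arabic*)]
\item $b_2^{(2)}(G)=0$;
\item $N_i$ is free for all large $i$;
\item $b_2^{\D_{kG}}(G)=0$ for every field $k$.
\end{enumerate}
If they hold, then $G$ has the Haagerup property.
\end{cor}

\begin{proof}
The ring $\D_{kG}$ exists for every $k$ by \cite[Corollary 1.3]{Jaikin}. Now (1) implies (2) by \cref{cor:free}, (2) implies (3) by \cref{prop:converse}, and (1) is the case $k=\Q$ of (3). Free groups have the Haagerup property, and it is preserved by extensions with amenable quotient \cite[Chapter 6]{CCJJV}.
\end{proof}

\begin{rem}
Some condition on the quotient is needed in \cref{thm:main}: the subgroups $m\Z^2\leqslant\Z^2$ eventually miss any finite set of non-trivial elements, but have dimension two. The dimension also need not drop by more than one. In $F_2\times F_2\times\Z$, the terms of the lower central series after the first have trivial intersection and torsion-free nilpotent quotients, and all of them have dimension two.
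\end{rem}

The proofs of \cref{lem:inverse,thm:split} use the Conradian condition only through \cref{thm:grater}(2) and \cref{thm:lt}. This suggests the following.

\begin{q}
Does \cref{thm:main} remain true if $G/N$ is only assumed to be left-orderable?
\end{q}

\end{document}
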